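# The exact exponent of linear and semidefinite programming bounds for codes over every alphabet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponential growth rate of Delsarte's linear programming bound for every alphabet size and every relative distance. Previously this was known only for binary codes. We show that Schrijver's semidefinite bound, and any subexponential level of the block-diagonal hierarchy, have the same exponent. This is new even for binary codes. We also obtain new bounds for arbitrary quantum codes. In particular, a qubit code that encodes at least one qubit has relative distance at most $1-\log 2+o(1)=0.3068\ldots+o(1)$.

## 1. Introduction

Logarithms are natural unless a base is shown. Fix $q\ge2$. For $x\in\mathbb Z_q^n$, let $|x|$ be the Hamming weight, and put $\hat f(y)=\sum_x f(x)e^{2\pi i\langle x,y\rangle/q}$. A function is *radial* if it depends only on $|x|$. Delsarte [De] showed that a code of minimum distance $d$ has size at most
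$$\mathrm{LP}(n,d)=\max\Big\{\sum_xA(x):\ A\text{ radial},\ A(0)=1,\ A\ge0,\ \hat A\ge0,\ A(x)=0\text{ for }0<|x|<d\Big\}.$$

### Previous results

**Linear programming.** For $q=2$, the bounds of [MRRW] stood until the improvements in [OAI, AG, GJL]. Salmon [S1, S2] then found the exact binary exponent of $\mathrm{LP}$.

For $q\ge3$ the exponent has remained open. The classical bounds are those of Aaltonen [Aa] and Ben-Haim–Litsyn [BL]. The best known bounds come from the classical–quantum channel criterion of Alrabiah and Guruswami [AG]. Akhiiarov, Boyvalenkov, Cherkashin and Raigorodskii [ABCR] arrange these in a strictly decreasing infinite hierarchy whose limit improves on the earlier explicit bounds.

**Semidefinite programming.** Schrijver's three-point bound [Sc] and its nonbinary version [GST] improve on $\mathrm{LP}$ at many finite lengths. Whether they improve its exponent has been open. The lack of an asymptotic analysis is discussed in [CJJ].

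**Quantum codes.** Ashikhmin and Litsyn [AL] extended the first MRRW bound to general qubit codes for $\delta\le0.3152$. Zhang and Chen [ZC] recently improved their result. Rains [R2] bounded the asymptotic relative distance of nontrivial codes by $(3-\sqrt3)/4=0.3169\ldots$ for qubits, and by $(1-D^{-2})/2$ in local dimension $D$.

### New results

Put
$$C_1=\{z\in\mathbb C:|z|=1\},\qquad C_2=\{z\in\mathbb C:2\operatorname{Re}z+(q-2)|z|^2=0\}.$$
Let $\mathcal L$ be the class of subharmonic functions $v$ on $\mathbb C$ with $v(z)\le\log(1+|z|)+O(1)$. For $0\le\tau\le\log q$, call $v\in\mathcal L$ *$\tau$-admissible* if
$$v\le0\ \text{ on }C_1,\qquad v(z)\le\log|1-z|-\tau\ \text{ on }C_2.\tag{1}$$
Let $V_\tau$ be the supremum of the $\tau$-admissible functions. Let
$$\Delta_q(\tau)=V_\tau'(1-)$$
be its left derivative at $1$ along the real axis. Lemma 5 shows that $\Delta_q$ is an increasing homeomorphism from $[0,\log q]$ onto $[0,1-1/q]$. Define
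$$R_q^*(\delta)=1-\frac{\Delta_q^{-1}(\delta)}{\log q}.$$

**Theorem 1.** For every $q\ge2$ and $0<\delta<1-1/q$,
$$\lim_{n\to\infty}\frac1n\log_q\mathrm{LP}(n,\lceil\delta n\rceil)=R_q^*(\delta).$$
For $q=2,3,4$, this exponent equals $1/2$ at, respectively,
$$\delta=\frac12-\frac1\pi,\qquad \delta=\frac49-\frac1{\pi\sqrt3},\qquad \delta=1-\log2 .$$
For $q\ge5$, define $p\in(0,1)$ by $p+1/p=q-2$. Then for $\log2\le\tau\le\log(q/2)$,
$$\Delta_q(\tau)=\frac{1-p}{1+p}\left(\frac{\tau-\log(1+p)}{\log(1/p)}+2\sum_{k\ge1}\frac{p^{2k}}{1+p^k}\right).\tag{2}$$

The case $q=2$ is Salmon's theorem. The cases $q\ge3$ are new. Proposition 10 shows that no channel bound is smaller than $R_q^*$. Hence $R_q^*$ is an upper bound on the rate of $q$-ary codes that is strictly smaller than every finite level of the hierarchy in [ABCR], at every $0<\delta<1-1/q$.

For the semidefinite bounds, take variables $X_x$, $x\in\mathbb Z_q^n$, with $X_x^2=X_x$, and write $X_S=\prod_{x\in S}X_x$. Let $\mathrm{SDP}_t(n,d)$ be the maximum of $\sum_x\tilde{\mathbb E}X_x$ over linear functionals $\tilde{\mathbb E}$ such that:

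- $\tilde{\mathbb E}1=1$;
- $\tilde{\mathbb E}X_S=0$ whenever $S$ contains two distinct words at distance less than $d$;
- for all disjoint $S,T$ with $|S|+|T|\le t$, and all real affine forms $\ell$,
$$\tilde{\mathbb E}\Big[X_S\prod_{u\in T}(1-X_u)\,\ell(X)^2\Big]\ge0.\tag{3}$$

Up to indexing, this is the block-diagonal hierarchy of [GLV], which refines the semidefinite Lovász–Schrijver hierarchy. The constraints in [Sc, GST] follow from those for $t=2$ by averaging over isometries. Those bounds therefore lie between $\mathrm{SDP}_2$ and $\mathrm{LP}$.

**Theorem 2.** Let $q\ge2$, $0<\delta<1-1/q$ and $R<R_q^*(\delta)$. There is $c>0$ such that $\mathrm{SDP}_t(n,\lceil\delta n\rceil)\ge q^{Rn}$ for all large $n$ and all $t\le e^{cn}$. Consequently, the bounds of [Sc, GST], and $\mathrm{SDP}_t$ for any $1\le t\le e^{o(n)}$, all have exponent exactly $R_q^*(\delta)$.

**Theorem 3.** Let $D\ge2$ and $\delta_D=\Delta_{D^2}(\log D)$. Consider $((n,K,d))_D$ quantum codes with $d\ge\delta n$, possibly degenerate and nonadditive.

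(a) If $0<\delta\le\delta_D$, then $\frac1n\log_DK\le2R^*_{D^2}(\delta)-1+o(1)$.

(b) If $\delta>\delta_D$ and $n$ is large, there is no such code with $K\ge2$.

Here $\delta_2=1-\log2=0.3068\ldots$, $\delta_3=0.4010\ldots$ and $\delta_4=0.4413\ldots$. Rains's values are $0.3169\ldots$, $0.4444\ldots$ and $0.46875$.

Theorem 2 does not cover Lasserre constraints involving squares of higher-degree polynomials, or hierarchies specific to linear codes. Theorem 3 does not use the shadow inequalities, which might improve it further.

### Method and credit

Our argument resembles the scheme that Yu and Wu [YW], building on [PS], use for Rényi–Sobolev inequalities and the Faber–Krahn problem on graph powers. They bound an $n$-dimensional optimum by the convex envelope of a one-letter quantity. They then attain the envelope by time sharing among one-letter functions and the method of types.

We work with *complex* one-letter functions. The generating function of a product of such functions is a polynomial $\prod_j(z-\zeta_j)$. Time sharing thus produces logarithmic potentials, and the convex envelope corresponds to the subharmonic envelope $V_\tau$. The main new step is to obtain the correct signs both before and after Fourier transformation. This rests on the reflection inequality in Lemma 4.

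For $q=2$, the envelope and the mass estimate (10) are due to Salmon [S1, S2], following [OAI, Chapter 1]. His matching upper bound uses a construction with many qubits, which we do not need. Proposition 6 is a two-sided version of an approximation idea of Bergweiler and Eremenko [BE]. Lemma 7 is a variant of De Angelis's positivity theorem [DA]. The moments in Lemma 9 have Kirkwood's product form and are in the spirit of [FK].

## 2. The envelope

Put $\lambda(z)=1+(q-1)z$ and $\sigma(z)=(1-z)/\lambda(z)$. Then $\sigma$ is an involution, $\lambda(z)\lambda(\sigma z)=q$, and
$$C_2=\{|1-z|=|\lambda(z)|\}\subset\{\operatorname{Re}z\le0\}.$$
Write $\Delta=\Delta_q$ and $\tau'=\log q-\tau$.

Real radial functions $f$ correspond bijectively to real polynomials $F(z)=\sum_xf(x)z^{|x|}=\sum_jF_jz^j$ of degree at most $n$. If $\hat F$ corresponds to $\hat f$, the MacWilliams identities are
$$\hat F(z)=\lambda(z)^nF(\sigma z),\qquad F(z)=q^{-n}\sum_y\hat f(y)\lambda(z)^{n-|y|}(1-z)^{|y|}.\tag{4}$$
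For a polynomial $\Phi$ of degree $m$, put $\Phi^*(z)=\lambda(z)^m\Phi(\sigma z)$.

By a *potential* we mean a continuous function $v(z)=c+\int\log|z-\zeta|\,d\mu(\zeta)$, where $\mu$ is a conjugation-invariant probability measure with compact support in $\mathbb C\setminus\mathbb R$. Its homogeneous form is $v[a,b]=c+\int\log|b-\zeta a|\,d\mu(\zeta)$. For an invertible real $2\times2$ matrix $M$, the function $(v\circ M)(z)=v[M(1,z)^{\mathsf T}]$ is again a potential. Set
$$J=\begin{pmatrix}1&q-1\\1&-1\end{pmatrix},\qquad v^*(z)=(v\circ J)(z)=v(\sigma z)+\log|\lambda(z)|.$$
Since $J^2=qI$, we have $v^{**}=v+\log q$. Call a function $v$ *peaked* if $v(z)\le v(|z|)$ for all $z$.

We use three standard facts.

- **(P1)** [ST, Theorem I.1.3] Let $E$ be compact of positive capacity, and let $\psi$ be bounded and lower semicontinuous on $E$. The functional $-\iint\log|z-\zeta|\,d\mu\,d\mu+2\int\psi\,d\mu$ has a unique minimizer $\mu$ among probability measures on $E$. For some $c$, the function $v=c+\int\log|z-\zeta|\,d\mu$ satisfies $v\le\psi$ on $E$ outside a polar set, and $v\ge\psi$ on $\operatorname{supp}\mu$.
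- **(P2)** [Ra, §3.8] If a subharmonic function is at most a continuous function on a circular arc or segment outside a polar set, then the inequality holds on the whole arc or segment.
- **(P3)** [Ra, Theorem 3.1.3] If the logarithmic potential of a compactly supported measure has continuous restriction to the support, it is continuous on $\mathbb C$.

For $0<\epsilon<1$, let $C_1^\epsilon=\{z\in C_1:|\operatorname{Im}z|\ge\epsilon\}$ and $C_2^\epsilon=\sigma(C_1^\epsilon)$. Both are compact subsets of $\mathbb C\setminus\mathbb R$.

**Lemma 4.** There is a largest $v_{\tau,\epsilon}\in\mathcal L$ satisfying (1) with $C_j^\epsilon$ in place of $C_j$. It is a peaked potential, and
$$v_{\tau,\epsilon}^*=v_{\tau',\epsilon}+\tau',\qquad\qquad v_{\tau,\epsilon}\le v_{\tau,\epsilon}^*-\tau\quad\text{if }\tau\le\tau'.\tag{5}$$

*Proof.* **Existence.** On $E=C_1^\epsilon\cup C_2^\epsilon$, let $\psi$ be the upper bound in (1), taking the minimum at common points. Take $\mu$ and $v$ from (P1). By uniqueness, $\mu$ is conjugation-invariant. By (P2), $v\le\psi$ on all of $E$, so $v=\psi$ on $\operatorname{supp}\mu$. The restriction of $v$ to the support is therefore both upper and lower semicontinuous. By (P3), $v$ is a potential.

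Suppose $u\in\mathcal L$ and $u\le\psi$ on $E$. Then $u-v$ is subharmonic off $\operatorname{supp}\mu$, bounded above near infinity, and nonpositive on $\operatorname{supp}\mu$. The maximum principle gives $u\le v$.

**Duality.** The function $v^*_{\tau,\epsilon}-\tau'$ satisfies the constraints for $\tau'$, so it is at most $v_{\tau',\epsilon}$. Exchanging $\tau$ and $\tau'$ and applying $*$ gives the reverse inequality. If $\tau\le\tau'$, then $v_{\tau,\epsilon}+\tau-\tau'$ also satisfies the constraints for $\tau'$. This proves (5).

**Peakedness.** In the open right half-plane, $\operatorname{supp}\mu$ lies in $C_1^\epsilon$, and $v=0$ on it.

Consider $v(-\bar z)-v(z)$ in this half-plane. It is subharmonic off $\operatorname{supp}\mu$, and it vanishes on the imaginary axis and at infinity. It is nonpositive on $\operatorname{supp}\mu$, because there $-\bar z\in C_1^\epsilon$. Hence
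$$v(-\bar z)\le v(z)\qquad(\operatorname{Re}z\ge0).\tag{6}$$

Now fix $0<\gamma<\pi$ and consider $g(z)=v(e^{i\gamma}z)-v(z)$ in the sector
$$-\gamma/2<\arg z<(\pi-\gamma)/2.$$
This sector lies in the right half-plane and contains the positive axis. The function $g$ is subharmonic off $\operatorname{supp}\mu$ and tends to $0$ at infinity. Moreover:

- On the lower edge, $e^{i\gamma}z=\bar z$, so $g=0$.
- On the upper edge, $e^{i\gamma}z=-\bar z$, so $g\le0$ by (6).
- If $z=e^{i\theta}\in\operatorname{supp}\mu$ lies in the sector, then $\sin^2(\theta+\gamma)-\sin^2\theta=\sin\gamma\,\sin(2\theta+\gamma)>0$. Thus $e^{i\gamma}z\in C_1^\epsilon$, and $g(z)\le0$.

By the maximum principle, $g(r)\le0$ for all $r>0$. Conjugation symmetry and continuity give the remaining angles. ∎

**Lemma 5.** As $\epsilon\downarrow0$, $v_{\tau,\epsilon}$ decreases to $V_\tau$. Off $C_1\cup C_2$, the limit is harmonic and the convergence is locally uniform with derivatives. The function $V_\tau$ is admissible and peaked, $V_\tau(r)$ is convex in $\log r$, and
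$$V_\tau(0+)=-\tau,\qquad V_\tau(1)=0,\qquad \Delta(\tau)=\sup_{0<r<1}\frac{V_\tau(r)}{\log r}=\sup_{0<r<1}rV_\tau'(r).\tag{7}$$
Finally, $\Delta$ is an increasing homeomorphism from $[0,\log q]$ onto $[0,1-1/q]$.

*Proof.* The functions $-\tau$ and $\log|\lambda/q|$ are admissible. The $v_{\tau,\epsilon}$ decrease and are at least $V_\tau\ge-\tau$. Their limit belongs to $\mathcal L$ and satisfies (1) at nonreal points, hence everywhere by (P2). So the limit is $V_\tau$. Harnack's theorem gives the stated convergence.

By Lemma 4, $V_\tau(r)=\max_{|z|=r}V_\tau(z)$, which is convex in $\log r$. Since $0\in C_2$ and $1\in C_1$, the two admissible functions above give $V_\tau(0)=-\tau$ and $V_\tau(1)=0$. Upper semicontinuity and $V_\tau\ge-\tau$ give $V_\tau(0+)=-\tau$. Convexity gives the rest of (7), and shows that $\Delta$ is finite.

Taking convex combinations and vertical translates of admissible functions shows that $V_\tau(r)$ is concave and $1$-Lipschitz in $\tau$. By (7), $\Delta$ is convex and lower semicontinuous on a closed interval, hence continuous.

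We have $V_0=0$ on the unit disc, so $\Delta(0)=0$. For $\tau>0$, (7) gives $\Delta(\tau)>0$. By convexity, $\Delta$ is strictly increasing. Lastly, (5) with $\tau=0$ gives $V_{\log q}(r)=\log(\lambda(r)/q)$ on $(0,1)$. Thus $\Delta(\log q)=1-1/q$. ∎

## 3. Time sharing

Put $w(r)=r/(1+r)^2$. Call a real polynomial $\Phi$ *strictly peaked* if it is positive on $[0,\infty)$ and, for some $\kappa>0$,
$$|\Phi(re^{i\theta})|\le\Phi(r)e^{-\kappa\theta^2w(r)}\qquad(r>0,\ |\theta|\le\pi).\tag{8}$$
Products of strictly peaked polynomials are strictly peaked. So is $a+bz$ for $a,b>0$, since $|a+bre^{i\theta}|^2=(a+br)^2-2abr(1-\cos\theta)$.

**Proposition 6.** Let $0<\tau<\log q$ and $\eta>0$. There is a polynomial $\Phi$ such that $\Phi$ and $\Phi^*$ are strictly peaked, have the same degree $m$, and satisfy:

(a) $\Phi'(1)/\Phi(1)<m(\Delta(\tau)+\eta)$ and $(\Phi^*)'(1)/\Phi^*(1)<m(\Delta(\tau')+\eta)$;

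(b) $\Phi(0)\le e^{-m(\tau-\eta)}\Phi(1)$;

(c) if $\tau\le\tau'$, then $\Phi(r)\le e^{-m(\tau-\eta)}\Phi^*(r)$ for all $r\ge0$.

*Proof.* **Step 1: a suitable potential.** Let $v$ be a peaked potential. The maximum principle in each variable shows that $v[a,b]\le v[a',b']$ whenever $|a|\le a'$ and $|b|\le b'$. Hence $v\circ M$ is peaked for every invertible $M$ with nonnegative entries.

Take $M=I+\beta J$ with $0<\beta<q^{-1/2}$. This matrix is invertible, has positive entries, and commutes with $J$. Put $u=v_{\tau,\epsilon}\circ M$. By (5), $u^*=v_{\tau',\epsilon}\circ M+\tau'$. So $u$ and $u^*$ are both peaked, and $u\le u^*-\tau$ if $\tau\le\tau'$. Explicitly,
$$u(z)=\log|1+\beta\lambda(z)|+v_{\tau,\epsilon}(\phi(z)),\qquad \phi(z)=\frac{\beta+(1-\beta)z}{1+\beta\lambda(z)}.$$
The points $\phi(0)$ and $\phi(1)$ lie in $(0,1)$. As $\beta\to0$, they tend to $0$ and $1$, and $\phi'(1)\to1$. Choose first $\beta$ and then $\epsilon$ small. Lemma 5 gives
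$$u'(1)<\Delta(\tau)+\tfrac\eta2,\qquad (u^*)'(1)<\Delta(\tau')+\tfrac\eta2,\qquad u(1)-u(0)>\tau-\tfrac\eta2.$$

**Step 2: discretization.** Write $u=c+\int\log|z-\zeta|\,d\mu$. For even $k\to\infty$, choose conjugation-invariant measures $\mu_k=\frac1k\sum_{j=1}^k\delta_{\zeta_j}$ on $\operatorname{supp}\mu$ that converge weakly to $\mu$. The polynomial $P_k=e^{kc}\prod_j(z-\zeta_j)$ is positive on $\mathbb R$. Put $e_k=\frac1k\log|P_k|-u$.

Choose $a>0$ so small that
$$\Omega_a=\{|z|\le a\}\cup\{|z|\ge1/a\}\cup\{|\arg z|\le a\}$$
misses $\operatorname{supp}\mu$. Then $e_k\to0$ uniformly on $\Omega_a$, and $e_k'(1)\to0$.

We also have $\limsup_k\sup_{\mathbb C}e_k\le0$. Indeed, if $z_k\to z\in\mathbb C$, upper semicontinuity of the kernel gives $\limsup\frac1k\log|P_k(z_k)|\le u(z)$, and $u$ is continuous.

We claim that, uniformly in $r>0$ and $|\theta|\le\pi$,
$$e_k(re^{i\theta})-e_k(r)\le o(1)\,\theta^2w(r).\tag{9}$$
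Outside $\Omega_a$, the quantity $\theta^2w(r)$ is bounded below, so (9) follows from the preceding observations. For $z=re^{i\theta}\in\Omega_a$,
$$\partial_\theta^2e_k(z)=\operatorname{Re}\int\frac{z\zeta}{(z-\zeta)^2}\,d(\mu_k-\mu)(\zeta)=o(1)\,w(r).$$
This estimate is uniform because the functions $\zeta\mapsto(1+|z|)^2\zeta/(z-\zeta)^2$, for $z\in\Omega_a$, are uniformly bounded and equicontinuous on $\operatorname{supp}\mu$. By symmetry, $\partial_\theta e_k=0$ at $\theta=0$. Taylor's theorem now gives (9).

The same argument applies to $u^*$ and $P_k^*$, whose measures are the images of $\mu$ and $\mu_k$ under $\sigma$.

**Step 3: strictness.** Put
$$\Phi=P_k^N(2+z)^k,\qquad\text{so that}\qquad\Phi^*=(P_k^*)^N\big(3+(2q-3)z\big)^k,\qquad m=(N+1)k.$$
Both linear factors are strictly peaked, and $u,u^*$ are peaked. By (9), for each fixed $N$ both $\Phi$ and $\Phi^*$ are strictly peaked when $k$ is large.

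Take $N$ large and then $k$ large. Then $\frac1m\log\Phi-u$ and $\frac1m\log\Phi^*-u^*$ are less than $\eta/4$ in absolute value on $[0,\infty)$, as are their derivatives at $1$. Step 1 gives (a)–(c). ∎

## 4. Coefficients of tensor powers

**Lemma 7.** Let $\Phi$ be strictly peaked of degree $m$, and put $\omega(r)=r\Phi'(r)/\Phi(r)$. Let $r_0\ge0$, and let $Q$ be a real polynomial of degree $l$ that is positive on $[r_0,\infty)$. For all large $k$:

(i) $[z^j]\,Q\Phi^k>0$ whenever $k\omega(r_0)\le j\le km+l$;

(ii) $[z^j]\,\Phi^k\ge k^{-1}\inf_{r>0}\Phi(r)^kr^{-j}$ whenever $0\le j\le km$.

*Proof.* Put $b(r)=r\omega'(r)$. The functions $(z\partial_z)^2\log\Phi$ and $(z\partial_z)^3\log\Phi$ are rational and vanish at $0$ and $\infty$. They have no poles in some closed sector around the positive axis, so they are $O(w(|z|))$ there. Hence, uniformly in $r$ and for small $|\theta|$,
$$\log\frac{\Phi(re^{i\theta})}{\Phi(r)}=i\omega(r)\theta-\tfrac12b(r)\theta^2+O(w(r)|\theta|^3).$$
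Together with (8), this gives $2\kappa w\le b\le Cw$. In particular, $\omega$ increases from $0$ to $m$, and $a:=\Phi'(0)/\Phi(0)>0$. Also $\min(\omega,m-\omega)=O(w)$.

Suppose (i) or (ii) fails along a sequence $k\to\infty$, $j=j_k$. For (ii), take $Q=1$ and $r_0=0$. After passing to a subsequence, one of three cases holds.

*Case 1: $j$ is constant.* Then $r_0=0$, and the coefficient is $(1+o(1))Q(0)\Phi(0)^k(ka)^j/j!$. This gives (i). Taking $r=1/k$ in the infimum gives (ii).

*Case 2: $km+l-j$ is constant.* Apply the same computation to $z^m\Phi(1/z)$, which is strictly peaked, and to $z^lQ(1/z)$, which has positive constant term.

*Case 3: $j\to\infty$ and $km-j\to\infty$.* Choose $r\ge r_0$ with $k\omega(r)=j$, and put $s^2=kb(r)$. Then $s\to\infty$ and $s=O(\sqrt k)$. Cauchy's formula gives
$$[z^j]\,Q\Phi^k=\frac{Q(r)\Phi(r)^k}{2\pi s\,r^j}\int_{-\pi s}^{\pi s}\frac{Q(re^{it/s})}{Q(r)}\left(\frac{\Phi(re^{it/s})}{\Phi(r)}\right)^ke^{-ijt/s}\,dt.$$
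On $[r_0,\infty)$ we have $Q(r)\ge c(1+r)^l$, so $Q(re^{i\theta})/Q(r)=1+O(|\theta|)$ uniformly. The integrand therefore tends pointwise to $e^{-t^2/2}$. By (8) it is bounded by a fixed Gaussian. So the integral tends to $\sqrt{2\pi}$, which gives (i) and (ii).

Each case contradicts the assumed failure. ∎

## 5. Upper bounds

### Classical codes

Let $0<\tau<\Delta^{-1}(\delta)$, and choose $\eta>0$ with $\Delta(\tau)+\eta<\delta$. Take $\Phi$ from Proposition 6. By (a), there are $1<s<r_0$ with $\omega(r_0)<\delta m$. Write $n=km+1+\nu$ with $0\le\nu<m$, and put
$$F=(s-z)\Phi^k,\qquad\text{so that}\qquad\hat F=\lambda^\nu\big(s-1+(s(q-1)+1)z\big)(\Phi^*)^k.$$
For large $n$, Lemma 7(i) with $Q=z-s$ shows that $f(x)\le0$ for $|x|\ge\delta n$. Applied to $\Phi^*$ with $Q=1$ and $r_0=0$, it shows that $\hat f\ge0$.

Every $A$ feasible for $\mathrm{LP}(n,\lceil\delta n\rceil)$ therefore satisfies
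$$f(0)\ge\sum_xf(x)A(x)=q^{-n}\sum_y\hat f(y)\hat A(y)\ge q^{-n}\hat f(0)\sum_xA(x).$$
By Proposition 6(b),
$$\mathrm{LP}(n,\lceil\delta n\rceil)\le q^n\frac{F(0)}{F(1)}\le\frac{s}{s-1}\,q^ne^{-km(\tau-\eta)}.$$
Let $n\to\infty$, then $\eta\downarrow0$, then $\tau\uparrow\Delta^{-1}(\delta)$. This proves the upper bound in Theorem 1.

### Proof of Theorem 3

Let $q=D^2$. We use the quantum MacWilliams relations [SL, R1], with each enumerator spread uniformly over its Hamming shells. They give radial functions $a,b$ with
$$a(0)=1,\qquad 0\le a\le b,\qquad a(x)=b(x)\ \text{ for }|x|<d,\qquad b=KD^{-n}\hat a.$$
If $f\le0$ on $\{|x|\ge d\}$, then $\sum_x(KD^{-n}\hat f-f)a=\sum_xf\,(b-a)\le0$. Consequently:

$(\ast)$ For such $f$, the polynomial $KD^{-n}\hat F-F$ cannot have nonnegative coefficients and a positive constant term.

**(a)** Use the polynomial $F$ constructed above. Now $\tau<\log D<\tau'$, so Proposition 6(c) applies. Both $\Phi^k$ and $(\Phi^*)^k$ have nonnegative coefficients. For $j\le km$, Lemma 7(ii) gives
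$$F_j\le s\inf_{r>0}\frac{\Phi(r)^k}{r^j}\le sk\,e^{-km(\tau-\eta)}\,[z^j](\Phi^*)^k\le\frac{sk}{s-1}e^{-km(\tau-\eta)}\hat F_j.$$
For $j>km$ we have $F_j\le0\le\hat F_j$. Thus $(\ast)$ forces
$$K\le\frac{sk}{s-1}D^ne^{-km(\tau-\eta)}.$$
Taking limits as before proves (a).

**(b)** Take $\tau=\tau'=\log D$ and $0<\eta<\delta-\delta_D$ in Proposition 6. The polynomial $\Psi=\Phi\Phi^*$ is strictly peaked of degree $2m$, and $\Psi^*=D^{2m}\Psi$. By Proposition 6(a), there is $r_0>1$ with $r_0\Psi'(r_0)/\Psi(r_0)<2m\delta$.

Put $L=1+(D-1)z$ and $N=(D+1)z-1$. Then $L^*=DL$ and $N^*=-DN$. The ratio $N/L$ increases on $[0,\infty)$, and equals $-1$ at $0$ and $1$ at $1$. Choose $1<c<N(r_0)/L(r_0)$ and an odd integer $l$ with $c^l>3$.

Write $n=2mk+l+\nu$ with $0\le\nu<2m$, and set
$$F=L^\nu\big(L^l-(N/c)^l\big)\Psi^k.$$
The middle factor is negative on $[r_0,\infty)$. By Lemma 7(i), applied for each of the finitely many $\nu$, we have $F_j\le0$ for $j\ge\delta n$ when $n$ is large. Moreover,
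$$D^{-n}\hat F=L^\nu\big(L^l+(N/c)^l\big)\Psi^k,\qquad 2D^{-n}\hat F-F=L^\nu\big(L^l+3(N/c)^l\big)\Psi^k.$$
Both middle factors here are positive on $[0,\infty)$. By Lemma 7(i), both polynomials have positive coefficients for large $n$. If $K\ge2$, so does $KD^{-n}\hat F-F$, contradicting $(\ast)$. ∎

*Remark.* The method of [AL, ZC] bounds $K$ by $D^n\max_{|x|<d}f(x)/\hat f(x)$, where $\hat f\ge0$ and $f\le0$ on $\{|x|\ge d\}$. The term $x=0$ is already at least $D^{-n}\mathrm{LP}(n,d)$. By Theorem 1, no such function can improve the exponent in Theorem 3(a).

## 6. Lower bounds

Fix $\tau$ with $\Delta^{-1}(\delta)<\tau<\log q$. Put $\rho=e^{-n\tau}$ and $B=\{x:|x|<\delta n\}$. We first show that an exponentially small change outside $B$ makes all Fourier coefficients of $-1_B$ much smaller than $1/\rho$.

**Lemma 8.** There is $c>0$ such that, for large $n$ and $\alpha=e^{-cn}$, some real radial $h$ satisfies
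$$h=-1\ \text{ on }B,\qquad |h|\le\alpha\ \text{ off }B,\qquad\|\hat h\|_\infty\le\alpha/\rho.$$

*Proof.* Let $f\ne0$ be real and radial, and put $\mathcal N=\|f\|_1+\rho^{-1}q^{-n}\|\hat f\|_1$. Norms are taken with counting measure. On $C_1$ we have $|F|\le\|f\|_1$. On $C_2$, (4) gives $|F(z)|\le q^{-n}|1-z|^n\|\hat f\|_1$. So $\frac1n\log(|F|/\mathcal N)$ is $\tau$-admissible. Since $V_\tau$ is peaked,
$$|F(z)|\le\mathcal Ne^{nV_\tau(|z|)}.$$

By (7), there is $r\in(0,1)$ with $2c:=\delta\log r-V_\tau(r)>0$. Cauchy's estimate on $|z|=r$ gives
$$\sum_{x\in B}|f(x)|=\sum_{j<\delta n}|F_j|\le ne^{-2cn}\mathcal N.\tag{10}$$
For large $n$, absorb the part of $\mathcal N$ coming from $B$ into the left side. This gives
$$\Big|\sum_Bf\Big|\le\alpha\Big(\sum_{B^c}|f|+\rho^{-1}q^{-n}\|\hat f\|_1\Big).$$

By the Hahn–Banach theorem, there are real radial $u_1,u_2$ with $|u_1|,|u_2|\le\alpha$ such that, for all real radial $f$,
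$$\sum_Bf=\sum_{B^c}u_1f+\rho^{-1}q^{-n}\sum u_2\hat f.$$
Define $h$ by $\hat h=-u_2/\rho$. By Parseval's identity, the last term is $-\sum hf$. Hence $h=-1$ on $B$ and $h=u_1$ off $B$. ∎

The matrix $H=(h(x-y))_{x,y}$ has operator norm $\|\hat h\|_\infty$. Therefore
$$1\le\|h\|_2\le\|H\|\le\alpha/\rho,\qquad\text{and in particular }\rho\le\alpha.\tag{11}$$

**Lemma 9.** If $1\le t\le1/(100\alpha)$, then $\mathrm{SDP}_t(n,\lceil\delta n\rceil)\ge\rho q^n$.

*Proof.* Put $g=1+h$. Then $0\le g\le1+\alpha$, and $g=0$ on $B$. Define
$$\tilde{\mathbb E}X_S=y(S):=\rho^{|S|}\prod_{\{x,x'\}\subset S}g(x-x'),$$
where the product is over pairs of distinct elements. The normalization and distance constraints hold, and the objective is $\rho q^n$. It remains to prove (3).

Fix $S$ and $T$. We may substitute $X_x=1$ for $x\in S$ and $X_x=0$ for $x\in T$ in $\ell$. So assume $\ell=a+\sum_{x\notin S\cup T}\varphi_xX_x$. For $U\subset T$, put
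$$p_x^U=\rho\prod_{u\in S\cup U}g(x-u),\qquad p_x=p_x^\varnothing.$$
Since $(1+\alpha)^t\le2$, we have
$$p^U_x\le2\rho,\qquad p_x^U\le2p_x,\qquad y(S\cup U)\le(2\rho)^{|U|}y(S).$$
Using $g(0)=0$, we find $\tilde{\mathbb E}[X_{S\cup U}\ell^2]=y(S\cup U)\,I_U$, where
$$I_U=\Big(a+\sum_xp_x^U\varphi_x\Big)^2+\sum_xp_x^U\varphi_x^2+\sum_{x,x'}h(x-x')\,p^U_x\varphi_x\,p^U_{x'}\varphi_{x'}.$$
By (11), the last term has absolute value at most $2\alpha\sum_xp_x^U\varphi_x^2$. In particular $I_U\ge0$. Put
$$W=\sum_xp_x\varphi_x^2,\qquad Z=\Big(a+\sum_xp_x\varphi_x\Big)^2+W.$$
Then $I_\varnothing\ge(1-2\alpha)Z$.

Telescoping the product gives $|p_x^U-p_x|\le2p_x\sum_{u\in U}|h(x-u)|$. By Cauchy–Schwarz and (11),
$$\Big(\sum_x(p_x^U-p_x)\varphi_x\Big)^2\le W\cdot2\rho\cdot4|U|^2\|h\|_2^2\le\frac{8|U|^2\alpha^2}{\rho}W.$$
Hence $I_U\le(3+16|U|^2\alpha^2/\rho)Z$.

The left side of (3) equals $\sum_{U\subset T}(-1)^{|U|}y(S\cup U)I_U$. It is therefore at least
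$$y(S)\,Z\left[1-2\alpha-\Big(3+\frac{16\alpha^2}\rho\Big)\sum_{j\ge1}\frac{j^2(2\rho t)^j}{j!}\right].$$
Since $2\rho t\le1/50$, the series is at most $4\rho t$. The bracket is thus at least
$$1-2\alpha-12\rho t-64\alpha^2t\ge1-78\alpha t>0.\qquad∎$$

**Proof of Theorem 2 and of the limit in Theorem 1.** We first check that $\mathrm{SDP}_t\le\mathrm{LP}$ for $t\ge1$. Average an optimal $\tilde{\mathbb E}$ over the isometries of Hamming space, and let $M$ be its objective value. Then $A(x)=\tilde{\mathbb E}[X_0X_x]/\tilde{\mathbb E}X_0$ is feasible for $\mathrm{LP}$, and
$$\sum_xA(x)=\frac1M\,\tilde{\mathbb E}\Big(\sum_xX_x\Big)^2\ge M.$$

Given $R<R_q^*(\delta)$, choose $\tau$ so close to $\Delta^{-1}(\delta)$ that $\rho q^n\ge q^{Rn}$. Lemma 9 gives the first claim of Theorem 2, after decreasing $c$. The upper bound of Section 5 now determines all the stated exponents. ∎

## 7. Closed forms

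Let $\Omega=\{|z|<1,\ |1-z|<|\lambda(z)|\}$. This domain contains $(0,1)$.

Suppose some continuous admissible function attains equality in (1) on both curves. Then $V_\tau$ also attains equality there. It is continuous at those points, being upper semicontinuous and bounded below by that function. Hence $V_\tau$ is the bounded harmonic function on $\Omega$ with the boundary values in (1).

Such a function exists in two situations:

- For $\tau=\frac12\log q$, take $\frac12\log\big((1+(q-1)|z|^2)/q\big)$. On $C_2$ we have $|1-z|^2=1+(q-1)|z|^2$.
- For $\log2\le\tau\le\log(q/2)$, take $\max(\log|z|,\ \log|1-z|-\tau)$. We have $|1-z|\le2$ on $C_1$, and $|1-z|\ge q|z|/2$ on $C_2$.

For $q\ne4$, take $p$ with $p+1/p=q-2$ and put $\xi=(z+p)/(1+pz)$. Then
$$1-z=\frac{(1+p)(1-\xi)}{1-p\xi},\qquad \xi(1)=1,\qquad \xi'(1)=\frac{1-p}{1+p}.$$

**The case $q\ge5$.** With $0<p<1$, the domain $\Omega$ becomes the annulus $p<|\xi|<1$. On $\xi=pe^{i\theta}$ the boundary value is
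$$\log(1+p)-\tau-\sum_{k\ge1}\frac{p^k-p^{2k}}k\cos k\theta.$$
So, with $\theta=\arg\xi$,
$$V_\tau=\frac{\tau-\log(1+p)}{\log(1/p)}\log|\xi|-\sum_{k\ge1}\frac{p^{2k}\,(|\xi|^{-k}-|\xi|^k)}{k(1+p^k)}\cos k\theta.$$
Differentiating at $z=1$ gives (2).

**The case $q=4$, $\tau=\log2$.** The map $s=(1-z)/(2(1+z))$ sends $\Omega$ to the strip $0<\operatorname{Re}s<1/2$. The boundary values are $0$ on the left and $\log|s/(s+\frac12)|$ on the right. The function
$$\log\left|\frac{\Gamma(1+s)\,\Gamma(\frac32-s)}{\Gamma(1-s)\,\Gamma(\frac32+s)}\right|$$
has these boundary values, is harmonic, and is bounded by Stirling's formula. It is therefore $V_\tau$. Its $s$-derivative at $0$ is $4\log2-4$, and $s'(1)=-1/4$. Thus $\Delta_4(\log2)=1-\log2$.

**The cases $q=2,3$, $\tau=\frac12\log q$.** Here $p=e^{i\phi}$ with $\phi=\pi/q$. In the coordinate $\log\xi=x+iy$, the domain is the strip $0<y<\phi$. The boundary value is $0$ at $y=0$. At $y=\phi$ it is
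$$\frac12\log\frac{\cosh x-\cos\phi}{\cosh x-\cos2\phi}=\int_0^\infty\frac{\cosh((\pi-2\phi)k)-\cosh((\pi-\phi)k)}{k\sinh\pi k}\cos kx\,dk.$$
This identity follows by integrating, over $\phi\le a\le2\phi$, the standard transform
$$\int_0^\infty\frac{\sinh((\pi-a)k)}{\sinh\pi k}\cos kx\,dk=\frac{\sin a}{2(\cosh x-\cos a)}.$$
The harmonic extension multiplies the integrand by $\sinh(ky)/\sinh(k\phi)$. Since $\xi'(1)=-i\tan(\phi/2)$, we obtain
$$\Delta_q(\tfrac12\log q)=\tan\frac\phi2\int_0^\infty\frac{\sinh((\pi-3\phi/2)k)}{\sinh(\pi k)\cosh(\phi k/2)}\,dk.$$
Substituting $t=\tanh(\phi k/2)$ gives, for $q=2$ and $q=3$ respectively,
$$\frac1\pi\int_0^1\frac{1-t^2}{1+t^2}\,dt=\frac12-\frac1\pi,\qquad\frac{\sqrt3}\pi\int_0^1\frac{1-t^2}{1+3t^2}\,dt=\frac49-\frac1{\pi\sqrt3}.$$
The first value agrees with [S1]. This completes the proof of Theorem 1. ∎

## 8. Comparison with the channel bounds

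Consider a finite-dimensional classical–quantum channel with uniform input on $\mathbb Z_q$. Let $s_0$ be the entropy of its average output state, and $s_1$ the average entropy of its output states. Its Holevo information is $\chi=s_0-s_1$. If its pretty good measurement has error probability $p_e<\delta$, then codes of relative distance $\delta$ have asymptotic rate at most $\chi/\log q$ [AG, ABCR].

**Proposition 10.** If $p_e<\delta<1-1/q$, then $\chi/\log q\ge R_q^*(\delta)$.

*Proof.* Let $W_x$, $x\in\mathbb Z_q^n$, be the product output states. Let $\bar W$ be their average, and work on its support. On Hermitian operators define the inner product
$$\langle Y,Z\rangle=q^{-2n}\operatorname{Tr}\big(\bar W^{-1/2}Y\bar W^{-1/2}Z\big).$$
Then $P(x,y)=\langle W_x,W_y\rangle$ is the joint law of the input and the pretty good measurement outcome. It is a product law with symbol error probability $p_e$. For $\tau$ and $h$ as in Lemma 8, the law of large numbers gives
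$$-\sum_{x,y}h(x-y)P(x,y)\to1.$$

Fix $\eta>0$. Let $\Pi$ be the spectral projection of $\bar W$ for eigenvalues at least $e^{-n(s_0+\eta)}$. Let $\Pi_x$ be that of $W_x$ for eigenvalues at most $e^{-n(s_1-\eta)}$. Put $W_x'=\Pi\,\Pi_xW_x\Pi_x\,\Pi$. Cauchy–Schwarz gives $\|W-\Pi W\Pi\|_1\le2\sqrt{\operatorname{Tr}W(I-\Pi)}$ for every state $W$. With the law of large numbers, this yields
$$\varepsilon_n:=q^{-n}\sum_x\|W_x-W_x'\|_1\to0.$$

The positive operators $q^{-n}\bar W^{-1/2}W_y\bar W^{-1/2}$ sum to $I$. Their primed versions sum to at most $I$, since $q^{-n}\sum_yW'_y\preceq\Pi\bar W\Pi\preceq\bar W$. Hence the Gram matrix $P'(x,y)=\langle W_x',W_y'\rangle$ satisfies $\sum_{x,y}|P-P'|\le2\varepsilon_n$. The two eigenvalue cutoffs give $\operatorname{Tr}P'\le q^{-n}e^{n(\chi+2\eta)}$.

Since $|h|\le1$, we conclude from (11) that
$$1-o(1)\le-\operatorname{Tr}(HP')\le\|H\|\operatorname{Tr}P'\le e^{n(\tau-\log q+\chi+2\eta)}.$$
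Let $n\to\infty$, then $\eta\downarrow0$, then $\tau\downarrow\Delta^{-1}(\delta)$. ∎

For $q=2$, the infimum of the channel bounds equals $R_2^*$ [S2]. We do not know whether the channel bounds approach $R_q^*$ when $q\ge3$.
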